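\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\g{\mathfrak g}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Ca{\mathcal C}
\def\Da{\mathcal D}
\def\Sa{\mathcal S}
\def\la{\lambda}
\def\om{\omega}
\def\ka{\kappa}
\def\1{\mathbf 1}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Tr{\operatorname{Tr}}
\newcommand{\bl}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Exceptional fusion categories]{Reconstruction of fusion categories of types $F_4$, $E_6$, $E_7$ and $E_8$ at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be of type $F_4$, $E_6$, $E_7$ or $E_8$, and let $k$ be any positive integer. We show that every ribbon category with the fusion rules of $\g$ at level $k$ is braided equivalent to a Galois conjugate of the Wess--Zumino--Witten category $\Ca(\g,k)$, up to a twist by a quadratic form on a group of order at most three. The main tool is a maximum principle for the Knizhnik--Zamolodchikov equation.
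\end{abstract}
\maketitle

The tensor categories which come from Lie theory are expected to be determined by their fusion rules, up to a few obvious modifications. Kazhdan and Wenzl \cite{KW} proved this in type $A$. For ribbon categories of orthogonal and symplectic type it is due to Tuba and Wenzl \cite{TW} and Copeland \cite{Co}. Such theorems are used to identify module categories of vertex algebras, see \cite{CGY} and \cite{LW} for recent examples in type $A$. The first exceptional type, $G_2$, was settled by Martirosyan and Wenzl \cite{MW}, who proposed the other exceptional types as the next problem. For these, parts of the centralizer algebras are understood \cite{We}, and so are the skein relations with few legs \cite{SW}, \cite{MST}. We know of no classification beyond the lowest levels.

Here we treat the four remaining types at every level. Let $\Da=\Ca(\g,k)$ be the modular category of integrable modules of level $k$ over the affine Lie algebra of $\g$. It can also be obtained from a quantum group at a root of unity, see \cite{BK}. A ribbon fusion category over $\C$ is \emph{of type $\g_k$} if it has the fusion rules of $\Da$.

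\medskip
\noindent{\bf Main theorem} (see Theorems \ref{rigidity} and \ref{classification}) Let $\g$ be of type $F_4$, $E_6$, $E_7$ or $E_8$, let $k\geq 1$, and let $\Ca$ be a ribbon category of type $\g_k$.

(a) If $\Ca$ is modular, it is braided equivalent to a Galois conjugate of $\Ca(\g,k)$.

(b) The category $\Ca$ is modular except possibly for $E_6$ with $3\nmid k$ and for $E_7$ with $k$ odd. In these cases it is the twist of a Galois conjugate of $\Ca(\g,k)$ by a quadratic form on $\Z/3$ or $\Z/2$, respectively.

(c) Let $k\geq3$, and $k\geq 4$ for $E_8$. Then two modular categories of type $\g_k$ are equivalent if and only if their modular data agree up to relabeling. Moreover, $\Ca(\g,k)$ is generated as a ribbon category by the trivalent vertices among its objects of smallest nontrivial classical dimension, together with the adjoint object for $E_6$ and $E_7$.
\medskip

The proof in \cite{MW} rests on the rigidity of small representations of braid groups. For $E_8$ the corresponding matrix blocks have size up to $304$, and at small level most of their rows are cut off by the walls of the Weyl alcove. Our argument does not compute these matrices.

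The first ingredient is a spanning theorem for four-point blocks, Theorem \ref{span}. Classically, the Casimir operators of the three channels of a four-point block add up to a scalar, so no vector has a large Casimir value in all three channels. We prove that this remains true in $\Ca(\g,k)$, with a bound independent of $k$. Together with the third Reidemeister move, it allows us to recover the matrix entries of the braiding by induction on the Casimir value. The induction uses only objects which exist at the given level. It shows that $\Da$ is determined by its modular data.

The second ingredient is the calculation of the modular data from the fusion rules. We solve the determinant equations of Anderson--Moore and Vafa for the twists, and then use a Gauss sum to find the order of the parameter and the dimensions.

The paper is organized as follows. Section 1 fixes notation and disposes of the lowest levels. The modular data are determined in Section 2. Section 3 contains the spanning theorem and the relations with at most four legs. The induction is carried out in Section 4, and the classification is deduced in Section 5.

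\section{Ribbon tensor categories of exceptional type}

\subsection{Weights and fusion rules}\label{weights}
We refer to \cite{BK} and \cite{EGNO} for ribbon categories. We write $\theta_\la$ and $d_\la$ for the twist and the dimension of a simple object, and $\sigma$ for a braiding.

Let $N$ be the rank of $\g$, and put $N'=N-1$. We use Bourbaki's numbering, and long roots have square length $2$. Let $P$, $R$ and $M$ be the weight lattice, the root lattice and the lattice spanned by the long roots. Let $W$ be the Weyl group and $\gamma$ the highest root. Put
$$\ell=k+h^\vee,\qquad P_k=\{\la \text{ dominant}:\ (\la,\gamma)\leq k\},\qquad C_\la=(\la,\la+2\rho).$$
We identify the simple objects of a category of type $\g_k$ with their labels in $P_k$. In $\Da$ we have $\theta_\la=\exp(\pi iC_\la/\ell)$. We abbreviate $\om_i+\om_j+\cdots$ to $[ij\cdots]$.

Let $X=[N]$, of classical dimension $26$, $27$, $56$ or $248$, and let $L=\gamma$ be the adjoint object. The classical tensor square of $X$ is $[NN]+[N']+[1]$ for $E_6$. It has the further summand $\1$ for $E_7$, and the further summands $\1$ and $X$ for $F_4$ and $E_8$. With $e$ as in the following table, $Q(\la)=eC_\la/2$ is an integer for all $\la\in P$.
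$$
\begin{array}{c|ccc|ccccc}
 & h^\vee & e & L & C_X & C_{[NN]} & C_{[N']} & C_{[1]} & C_{[N'N]}\\ \hline
F_4 & 9 & 2 & [1] & 12 & 26 & 24 & 18 & 39\\
E_6 & 12 & 3 & [2] & 52/3 & 112/3 & 100/3 & 52/3 & 54\\
E_7 & 18 & 4 & [1] & 57/2 & 60 & 56 & 36 & 177/2\\
E_8 & 30 & 1 & [8] & 60 & 124 & 120 & 96 & 186
\end{array}
$$

We use the following standard facts about the fusion rules, for weights in $P_k$. Multiplicities are at most the classical ones. The multiplicity of $\mu$ in $\la\otimes\ka$ is $1$ if $\mu-\la\in W\ka$. In type $E$, the multiplicity of $\la$ in $\la\otimes L$ is one less than the number of nonzero affine Dynkin labels $\la_0,\dots,\la_N$. In type $F_4$, the multiplicity of $\la$ in $\la\otimes X$ is the number of nonzero labels among $\la_3,\la_4$. These facts describe $\la\otimes X$ completely, and also $\la\otimes L$ in type $E$.

\subsection{Galois conjugates, twists and the lowest levels}
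A \emph{Galois conjugate} of $\Ca$ is obtained by applying a field automorphism of $\C$ to its structure constants. A category of type $\g_k$ is graded by $P/R$. A quadratic form on $P/R$ defines a pointed ribbon category $\mathcal P$, and the \emph{twist} of $\Ca$ by this form is the subcategory $\bigoplus_{i\in P/R}\Ca_i\boxtimes\mathcal P_i$ of $\Ca\boxtimes\mathcal P$. Both operations preserve the fusion rules.

\begin{lemma}\label{low}
Parts (a) and (b) of the main theorem hold for $k\leq2$, and for $E_8$ with $k=3$.
\end{lemma}

\begin{proof}
At level $1$ the fusion rules are pointed in type $E$, and are the Fibonacci rules for $F_4$. At level $2$ they are those of $SO(3)_9$, $SO(3)_5\times\Z/3$, Fibonacci $\times$ Ising, and Ising for $F_4$, $E_6$, $E_7$ and $E_8$ respectively. For $E_8$ at level $3$ they are those of $SO(3)_9$. See for instance \cite{Ro}.

Pointed braided categories are classified by quadratic forms. For $m=5,7,11$, the ribbon categories with the rules of $SO(3)_{m-2}$ form one Galois orbit, indexed by the primitive $m$-th roots of unity (\cite{FK}, \cite{TW}; see also \cite[Section 1]{MW}). The braided Ising categories form one orbit, indexed by the primitive $16$-th roots of unity \cite[Appendix B]{DGNO}. The categories in these orbits are modular, so they split off as Deligne factors \cite{Mu}. In the two product cases the factors can be conjugated independently, since the roots of unity involved have coprime orders.
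\end{proof}

\emph{From now on we assume $k\geq3$, and $k\geq4$ for $E_8$.}

\subsection{Blocks and channels}\label{blocks}
A \emph{block} is a space $\Hom(\1,A_1\otimes A_2\otimes A_3\otimes A_4)$ with simple $A_i$. We draw its elements in a disc with four legs on the boundary. A \emph{tree} consists of two trivalent vertices joined by an edge, which is labeled by a simple object. There are two planar shapes of trees. There are also two shapes which join opposite legs, with one crossing of either sign. We call these four shapes \emph{channels}. The trees in any one channel span the block.

A \emph{triple} consists of the two planar channels and one of the crossed ones. Its members play symmetric roles, as they are permuted by braiding the legs. Covectors are drawn as mirror images of trees. The pairing of trees from two different channels of a triple is an unknotted tetrahedron, up to half twists at the vertices.

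Write the group $\C^\times$ additively, and let $t_\la$ be $\theta_\la$ in this notation. If the block has dimension $n$, each channel has $n$ labels, counted with multiplicity. Taking determinants in the lantern relation gives the equation of \cite{AM} and \cite{Va}, see \cite[Section 3.1]{BK}:
\begin{equation}\label{vafa}
\text{the sum of the $3n$ values } t_\ka \text{ over a triple}\ =\ n\,(t_{A_1}+t_{A_2}+t_{A_3}+t_{A_4}).
\end{equation}
We call a block \emph{full} if it has the same dimension as for $\g$-modules. For a full block the function $\la\mapsto C_\la$ satisfies \eqref{vafa}, because the Casimir operators of the three channels add up to $\sum C_{A_i}$. For an arbitrary block it satisfies \eqref{vafa} modulo $2\ell$, because \eqref{vafa} holds in $\Da$.

Let $\bl\la\nu$ be the block $\Hom(\nu,\la\otimes X\otimes X)$. Its \emph{paths} are the $\mu$ with $\mu\subset\la\otimes X$ and $\nu\subset\mu\otimes X$. The labels in its third channel are the summands $Z$ of $X\otimes X$ with $\nu\subset\la\otimes Z$. Equation \eqref{vafa} becomes
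\begin{equation}\label{vafaX}
n(t_\la+t_\nu)-2\sum_\mu t_\mu=\sum_Z(t_Z-2t_X).
\end{equation}
For $\la=X$ the lists of the $\mu$ and of the $Z$ coincide.

\section{Getting the modular data from the fusion rules}

In this section $\Ca$ is a ribbon category of type $\g_k$.

\subsection{The twists of the smallest objects}

\begin{lemma}\label{small}
There is $\xi\in\C^\times$ such that $t_\la=Q(\la)\xi$ for $\la=X$, $[NN]$, $[N']$, $[1]$ and $[1N]$. The same formula holds for $[N'N]$ if $\g\neq E_7$, for $[3]$ in type $E$, and for $[2]$ in type $E_6$.
\end{lemma}

\begin{proof}
Put $x=t_X$, $a=t_{[NN]}-2x$, $b=t_{[N']}-2x$ and $c=t_{[1]}-2x$. The block $\bl X{[N'N]}$ has paths $[NN],[N']$, and $\bl X{[1N]}$ has paths $[NN],[N'],[1]$. Hence
\begin{equation}\label{hook}
2t_{[N'N]}=6x+3a+3b,\qquad 3t_{[1N]}=9x+3(a+b+c).
\end{equation}
In type $E$ we also have the following blocks. The last one is absent for $E_8$ with $k=4$.
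$$
\begin{array}{c|c|c|l}
\text{block}&\text{paths}&Z&\text{equation}\\ \hline
\bl X{[2]}&[N'],[1]&[N'],[1]&2t_{[2]}=6x+3b+3c\\
\bl{[NN]}{[3]}&[1N]&[N']&t_{[3]}=2t_{[1N]}-2x-a+b\\
\bl{[1]}{[3]}&[2],[1N]&[N'],[1]&2t_{[3]}=2t_{[2]}+2t_{[1N]}-4x+b-c\\
\bl{[1]}{[2N]}&[2],[1N]&[NN],[N']&2t_{[2N]}=2t_{[2]}+2t_{[1N]}-4x+a+b-2c
\end{array}
$$
The first three determine $2t_{[1N]}$. With \eqref{hook} we obtain, in type $E$,
\begin{equation}\label{typeE}
t_{[1N]}=3x+a+b+c,\quad t_{[3]}=4x+a+3b+2c,\quad 2t_{[2N]}=8x+3a+6b+3c.
\end{equation}

\emph{Type $E_6$.} Duality gives $t_{[1]}=x$ and $t_{[3]}=t_{[5]}$, so $c=-x$ and $a=-2b$. The block $\bl X{[4]}$ has the single path $[5]$, so $t_{[4]}=3x+3b$. The three channels of $\Hom([4],[2]\otimes X\otimes X^*)$ have labels $\{[3],[26]\}$, $\{[5],[12]\}$ and $\{[2],[16]\}$. As $[12]$ is dual to $[26]$, equations \eqref{vafa} and \eqref{typeE} give $t_{[2]}=x-5b$. Comparison with $2t_{[2]}=3x+3b$ gives $x=-13b$. We take $\xi=t_{[56]}-3x+b$, for which $2\xi=-b$.

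\emph{Type $E_7$.} The block $\bl XX$ gives $2x+3(a+b+c)=0$. The block $\bl{[1]}{[77]}$ has paths $X,[17]$ and $Z=[77],[6]$, which gives $a=-3b$. The block $\bl{[2]}{[2]}$ has paths $[1],[6],[3],[27]$, and each of the four $Z$ occurs once. This gives $2x=6a+3b-2c$. Hence $c=21b$ and $2x=-57b$. We take $\xi=x+28b$, for which $2\xi=-b$.

\emph{Types $F_4$ and $E_8$.} The block $\bl XX$ gives $x+3(a+b+c)=0$. The block $\bl X{[N']}$, with paths $X,[1],[N'],[NN]$, then gives $4b=0$. Let $\nu=[44]$ for $F_4$ and $\nu=[1]$ for $E_8$. Then $\bl X\nu$ has paths $X,[N'],\nu$ and gives $3b=0$. So $b=0$ and $x=-3a-3c$. We take $\xi=t_{[N'N]}-3x-a$, for which $2\xi=a$. It remains to show $c=-3a$ for $F_4$ and $c=-6a$ for $E_8$, and to treat $[14]$ for $F_4$.

For $F_4$, the block $\bl X{[1]}$ has paths $X,[3]$. It gives $x=-2c$, hence $c=-3a$. The full blocks $\bl X{[2]}$, with path $[3]$, and $\bl{[1]}{[2]}$, with paths $[3],[14]$, give $2t_{[14]}=2Q([14])\xi$. By \eqref{hook} the same holds with $3$ in place of $2$.

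For $E_8$ we use $\bl{[2]}{[6]}$, where $t_{[6]}=3x$ by the block $\bl X{[6]}$. If $k\geq5$, the paths are $[7],[2],[18],[3],[6],[28]$, and $Z=X,[1],[7],[7],[88],[88]$. This gives $x=-9a-4c$, hence $c=-6a$. If $k=4$, the paths are $[7],[2],[18],[3]$, and $Z=X,[1],[7],[88]$. This gives $x=5a+4c$. (In both cases $X$ occurs once, and the other $Z$ are forced by the remarks after \eqref{vafa}.) For $k=4$ the block $\bl X{[88]}$ has only the paths $X,[7]$ and gives $x=-2a$. Thus $7a+4c=0=a+3c$, and again $c=-6a$.
\end{proof}

\subsection{All twists}

\begin{proposition}\label{twists}
In multiplicative notation, $\theta_\la=\xi^{Q(\la)}$ for all $\la\in P_k$, and $\xi^{e\ell}=1$.
\end{proposition}

\begin{proof}
We keep the additive notation. Put $\phi_\la=t_\la-Q(\la)\xi$ and $\beta(\la,\mu)=\phi_{\la+\mu}-\phi_\la-\phi_\mu$. The function $\phi$ satisfies \eqref{vafa} for full blocks. This gives three rules, valid when the weights involved lie in $P_k$.

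(R1) $\beta(\la+\mu,\ka)=\beta(\la,\ka)+\beta(\mu,\ka)$. This comes from the one-dimensional block $\Hom(\la+\mu+\ka,\la\otimes\mu\otimes\ka)$. It reduces all our claims about $\phi$ to the weights $[i]$ and $[ij]$.

(R2) $n(\phi_\la+\phi_\nu)=2\sum_\mu\phi_\mu$ if $\bl\la\nu$ is full of dimension $n$.

(R3) In type $E$, let $\alpha$ be the sum of the simple roots on the segment from $i$ to $i'$ in the Dynkin diagram, and let $j$ lie off this segment. Then $\beta([ii']-\alpha,[j])=\beta([i],[j])+\beta([i'],[j])$. Indeed, $\Hom([ii'j]-\alpha,[i]\otimes[i']\otimes[j])$ is one-dimensional, as one sees in the Levi subalgebra of the segment. For $(i,i')=(1,1),(2,N),(1,N),(1,2)$, the weight $[ii']-\alpha$ is $[3],[3],[2],[5]$.

\emph{Step 1: $2\phi=0$.} Let $\Lambda^0=0$ and $\Lambda^p=[N+1-p]$, where $p\leq3$ for $F_4$ and $p\leq N-3$ in type $E$. The weights $\Lambda^p-\Lambda^{p-1}$ of $X$ differ pairwise by roots. Consider $\nu=\Lambda^p+\ka$, where $p\geq2$ and $\ka$ is zero or a fundamental weight other than $\Lambda^{p-1}$. Then
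\begin{equation}\label{column}
\bl{\Lambda^{p-2}+\ka}{\nu}\quad\text{is full, with the single path }\Lambda^{p-1}+\ka.
\end{equation}
Also $\bl{\Lambda^{p-1}}{\Lambda^p+X}$ is full, with paths $\Lambda^p$ and $\Lambda^{p-1}+X$. Induction with (R2) shows that $2\phi$ vanishes on all $\Lambda^p+\Lambda^{p'}$. By \eqref{column}, the weights $\Lambda^p+[j]$ for the remaining nodes $j$ are reduced to $[j]$ and $[jN]$. The block $\bl{[NN]}{[11]}$ has the single path $[1N]$, so $\phi_{[11]}=0$. This finishes the step for $F_4$.

In type $E$, the table in the proof of Lemma \ref{small} gives $2\phi_{[2]}=2\phi_{[2N]}=0$. The block $\bl{[2]}{[12]}$ has paths $[3],[2N]$, so $2\phi_{[12]}=0$. The block $\bl{[11]}{[22]}$ has the single path $[12]$, so $\phi_{[22]}=0$. Finally, (R3) expresses $\phi$ at $[3N],[23],[33]$ and $[13]$ as integer combinations of values already treated.

\emph{Step 2: $e\ell\xi=0$.} For $\g\neq E_8$ put $\la=\gamma+(k-2)\om_N$ and $\nu=k\om_N$. For $E_8$ let $\nu$ be the weight of level $k$ of the form $j\om_8$ or $\om_7+j\om_8$, and put $\la=\nu-\gamma$. Then $\phi_\la=\phi_\nu=0$ by (R1) and Lemma \ref{small}. For $E_6$ this uses $\phi_{[26]}=0$, which is (R3) for $(1,2)$ and $j=6$.

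The block $\bl\la\nu$ has exactly one path $\mu$ fewer than its classical counterpart. It is $\mu=\la+\om_N$ for $\g\neq E_8$, and one copy of $\mu=\nu$ for $E_8$. In all cases
$$C_\la+C_\nu-2C_\mu=C_{[NN]}-2C_X-2\ell.$$
So exactly one $Z\neq\1$ is lost, and \eqref{vafaX} in $\Da$ gives $C_Z\equiv C_{[NN]}$ modulo $2\ell$. By the table in Section \ref{weights} this forces $Z=[NN]$. Hence the two sides of \eqref{vafaX}, evaluated on $Q$, differ by exactly $e\ell$. Since $t$ and $\phi$ both satisfy this equation, $e\ell\xi=0$.

\emph{Step 3: $\phi=0$.} By Step 2, $\phi$ satisfies \eqref{vafa} for all blocks. Hence $\phi_\la=\phi_\nu$ whenever $\bl\la\nu$ has odd dimension. By \eqref{column}, each $\Lambda^p+\Lambda^{p'}$ is linked in this way to $0$, $X$, $[NN]$ or $[N'N]$. In view of Step 1, it remains to treat $[67]$ for $E_7$, and $[2]$, $[2N]$, $[12]$ in type $E$. For $E_6$ we have done so, since $[12]$ is dual to $[26]$. For $E_7$ and $E_8$ we have these blocks of odd dimension.
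$$
\begin{array}{c|c|c|l}
 &\text{block}&\text{levels}&\text{paths}\\ \hline
E_7&\bl{[17]}{[67]}&k\geq3&[77],[6],[27],\text{ and }[16],[177]\text{ if }k\geq4\\
E_7&\bl{[5]}{[2]}&k\geq3&[6],[3],[27]\\
E_7&\bl{[3]}{[27]}&k=3&[2],[17],[5]\\
E_8&\bl{[7]}{[2]}&k\geq4&[1],[7],[2],[18],[6]\\
E_8&\bl{[78]}{[28]}&k\geq5&[18],[6],[17],[78],[28],\text{ and }[188],[68],[78],[28]\text{ if }k\geq6\\
E_8&\bl{[28]}{[12]}&k=5&[3],[17],[5],[28],[12]
\end{array}
$$
For $E_7$ with $k\geq4$, rule (R3) for $(1,2)$ and $j=7$ gives $\phi_{[27]}=0$. In all remaining cases where $[12]\in P_k$ we also have $[22]\in P_k$. Then (R3) for $(1,N)$ and $j=2$ gives $\phi_{[12]}=0$.
\end{proof}

\subsection{Modularity}
We use two known facts about the fusion ring, valid for $k\geq3$. Every fusion subring either consists of invertible objects or contains $P_k\cap R$ \cite[Theorem 1]{Sa}. The Frobenius--Perron dimension of the whole ring is irrational \cite[Figures 1 and 2]{GS}. Nontrivial invertible objects exist only for $E_6$ and $E_7$, where $J=k\om_N$ generates a group of order $3$ or $2$.

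\begin{lemma}\label{modular}
If $\Ca$ is not modular, then $\g=E_6$ and $3\nmid k$, or $\g=E_7$ and $k$ is odd. In these cases some twist of $\Ca$ is modular.
\end{lemma}

\begin{proof}
Symmetric fusion categories have integer Frobenius--Perron dimensions, so the degree zero part $\Ca_0$ is not symmetric. Hence the centralizer of $\Ca_0$ consists of sums of invertible objects. If $\Ca$ is not modular, its transparent simple objects are therefore the powers of $J$. If $J\notin R$, a twist by a nondegenerate form makes $J$ non-transparent, and the result is modular.

Suppose that $J$ is transparent and $J\in R$. Let $s_\la$ be the character $\mu\mapsto S_{\la\mu}/d_\la$ of the fusion ring. By \cite[Section 2]{Mu}, the function $\sum_\la d_\la^2s_\la$ is supported on the transparent objects. It is therefore unchanged under multiplication by a nontrivial character $\psi$ of $P/R$. Distinct characters are linearly independent and $d_\la^2>0$, so $\psi d=s_\la$ for some $\la$. Then $S_{\la\mu}=d_\la d_\mu$ for all $\mu$ in $\Ca_0$, which means that $\la$ centralizes $\Ca_0$ \cite[Section 2]{Mu}. So $\la$ is a power of $J$ and $s_\la=d$, a contradiction.
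\end{proof}

\subsection{Getting dimensions from twists}

\begin{proposition}\label{data}
Let $\Ca$ be modular. After a Galois conjugation, and for $E_7$ possibly a change of the ribbon structure, $\Ca$ has the same twists and dimensions as $\Da$.
\end{proposition}

\begin{proof}
Write $\xi=\exp(2\pi ip/e\ell)$. On the finite group $\Gamma=P/\ell M$ we have the nondegenerate pairing $\{u,v\}=\exp(2\pi i(u,v)/\ell)$ and the functions
$$g(v)=\exp(\pi ip(v,v)/\ell),\qquad G(u)=\sum_{v\in\Gamma}g(v)\{u,v\},\qquad A_u(v)=\sum_{w\in W}\operatorname{sign}(w)\{wu,v\}.$$
The characters of the fusion ring are $\chi_z(\la)=A_{\la+\rho}(z)/A_\rho(z)$ for $z\in P_k+\rho$. Let $d=\chi_y$. As $\Ca$ is modular, each $\chi_z$ equals some $s_\mu$. Now $\sum_\la d_\la\theta_\la s_\mu(\la)$ is $\theta_\mu^{-1}$ times the nonzero Gauss sum of $\Ca$, see \cite[Section 3.1]{BK}. We insert $\theta_\la=g(\la+\rho)/g(\rho)$ and unfold the sum from the alcove to $\Gamma$. It follows that
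\begin{equation}\label{gauss}
A_\rho(z)^{-1}\sum_{w\in W}\operatorname{sign}(w)\,G(y+wz)
\end{equation}
is nonzero, with absolute value independent of $z$.

Suppose that a prime $r$ divides both $p$ and $e\ell$. If $rv=0$ in $\Gamma$, then $g(v'+v)=g(v')g(v)$ for all $v'$, so $G(u)=g(v)\{u,v\}G(u)$. Hence $G$ is supported on a single coset of $r\Gamma$. By \eqref{gauss}, all elements of $P_k+\rho$ are $W$-conjugate modulo $rP+\ell M$.

If $r\mid e$, this lattice lies in $M$, so all $C_\la$ are even integers. The table in Section \ref{weights} shows that this is false. If $r\nmid e$, the lattice is $rP$, and $r$ divides all $Q(\la)$. But the values of $Q$ at $X,[NN],[N'],[N'N]$ have no common factor. This is a contradiction unless $\g=E_8$, $k=4$ and $r=2$, where $[N'N]\notin P_k$. In that case $\ell=34$, and the values of $Q$ on $P_4$ are $0,30,48,60,62,72,80,90,98,100$. So we may replace an even $p$ by $p+17$.

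Thus $p$ is prime to $e\ell$, and after a Galois conjugation $p=1$. Then $G(u)=G(0)g(u)^{-1}$, and \eqref{gauss} says that $|\chi_z(y-\rho)|$ does not depend on $z$. So the product of the object $y-\rho$ with its dual is a multiple of $\1$, and $y-\rho$ is invertible. Hence $d$ is the dimension function of $\Da$ times a character of $P/R$. Since $d_\la=d_{\la^*}$, this character is trivial unless $\g=E_7$.

If it is nontrivial, we multiply the ribbon structure by it. This makes the dimensions positive and replaces $\xi$ by $-\xi$. A further Galois conjugation takes $-\xi$ back to $\xi$ and fixes the dimensions, which lie in $\mathbb Q(\xi^2)$.
\end{proof}

\section{Spanning sets for blocks}

Let $\Sa=\{X\}$ for $F_4$ and $E_8$, let $\Sa=\{X,X^*,L\}$ for $E_6$, and let $\Sa=\{X,L\}$ for $E_7$. Put $\Sa_0=\Sa\cup\{\1\}$. For $A\in\Sa$, the classical module $A\otimes A$ is multiplicity free, and its summands have distinct Casimir values.

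\subsection{A maximum principle}

\begin{theorem}\label{span}
Consider a block of $\Da$ with legs $A_1,\dots,A_4$, and a triple of channels. Let $s$, $t$, $u$ be real numbers, attached to the channels which join $A_2$ to $A_1$, $A_3$, $A_4$ respectively. Assume that one of the following holds.

(a) $s+t+u>C_{A_1}+C_{A_2}+C_{A_3}+C_{A_4}$.

(b) Equality holds in (a), $A_2=A_3\in\Sa$, and $s\neq u$.

\noindent Then the block is spanned by the trees in these channels whose labels have Casimir value less than $s$, $t$ and $u$ respectively.
\end{theorem}

\begin{proof}
Write $C_i=C_{A_i}$. We use the construction of $\Da$ by conformal blocks, see \cite{TK}, \cite{HL}, \cite[Chapter 7]{BK}. It identifies the dual of the block with a space of solutions of the Knizhnik--Zamolodchikov equation
$$\ell f'(z)=\Big(\frac{\Omega_{12}}z+\frac{\Omega_{23}}{z-1}\Big)f(z)$$
on the upper half plane (the lower half plane for the other triple). Here $f$ takes values in the $\g$-invariant functionals on the classical tensor product. The three channels correspond to the points $0$, $1$ and $\infty$. A solution which belongs to the label $\ka$ in the channel at $0$ is $z^{(C_\ka-C_1-C_2)/2\ell}$ times a function holomorphic at $0$. The same holds at $1$ with $(z-1)^{(C_\ka-C_2-C_3)/2\ell}$, and at $\infty$ with $z^{-(C_\ka+C_2-C_4)/2\ell}$.

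Let $f$ annihilate the trees in the statement. Put
$$\alpha=\frac{s-C_1-C_2}{2\ell},\qquad \beta=\frac{t-C_2-C_3}{2\ell},\qquad F(z)=z^{-\alpha}(z-1)^{-\beta}f(z).$$
Then $F$ is bounded near $0$ and $1$. At infinity it is $O(|z|^{-\epsilon})$, where $2\ell\epsilon=s+t+u-\sum C_i\geq0$.

The operators $\Omega_{ij}$ are self-adjoint for an inner product which is invariant under the compact form of $\g$. So $F'=K(z)F$, where $K(z)$ is self-adjoint for real $z\neq0,1$. Hence $\langle F',F\rangle$ is real at these points, which says that the normal derivative of $\|F\|^2$ vanishes there. Reflection in the real axis therefore extends $\|F\|^2$ to a bounded subharmonic function on $\C\setminus\{0,1\}$. Such a function is constant. Since $\Delta\|F\|^2=4\|F'\|^2$, also $F$ is constant. In case (a) we have $\epsilon>0$, so $F=0$.

In case (b), suppose $F\neq0$. By the differential equation, $F$ is an eigenvector of the Casimir operators of $A_1\otimes A_2$ and $A_2\otimes A_3$, with eigenvalues $s$ and $t$. So the Casimir operator of $A_1\otimes A_3$ acts on it by $u$. Moreover $F$ is supported on one simple summand of $A_2\otimes A_3$, so it is an eigenvector of the flip of these two factors. This gives $s=u$, a contradiction.
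\end{proof}

\subsection{Webs with at most four legs}
\emph{Until the end of Section 4, $\Ca$ is a ribbon category of type $\g_k$ with the same twists and dimensions as $\Da$.} It then has the same $S$-matrix. We say that a quantity \emph{agrees} if it has the same value in $\Ca$ and in $\Da$.

We transfer relations from $\Da$ to $\Ca$ by Gram matrices, as is common in skein theory \cite{MPS}. Suppose we have corresponding families of vectors and of covectors for a block in the two categories. Suppose that both families span in $\Da$ and that all pairings agree. As the two blocks have equal dimension, the families also span in $\Ca$, and they satisfy the same linear relations there. We call this the \emph{transfer principle}.

The nonzero spaces of trivalent vertices with labels in $\Sa$ are one-dimensional. Their labels are $(X,X,X)$ for $F_4$ and $E_8$, and $(X,X^*,L)$ and $(L,L,L)$ for $E_6$ and $E_7$. For $E_6$ there are also $(X,X,X)$ and its dual. We choose such vertices, and self-dualities of the self-dual objects in $\Sa$. Vertices with permuted labels are defined by braiding. A \emph{web} is a ribbon graph with labels in $\Sa$ built from these vertices.

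The trace of $\sigma$ on $\Hom(Z,A\otimes A)$ is determined by the modular data \cite[Proposition 2.3]{BDG}. So for $A\in\Sa$ the eigenvalue $\varepsilon_Z$ of $\sigma$ on $Z\subset A\otimes A$ agrees. Note that $\varepsilon_Z^2=\theta_Z\theta_A^{-2}$. It follows that the Frobenius--Schur indicators agree, and so do the scalars produced by half twists of vertices.

\begin{lemma}\label{tetra}
The vertices can be chosen so that all unknotted theta graphs and tetrahedra with labels in $\Sa_0$ agree.
\end{lemma}

\begin{proof}
Scale the vertices so that the theta graphs agree. Let $H\in\End(A\otimes A)$ consist of two parallel strands joined by a rung. We take either $A=X$ with rung $L$ for $E_6$ and $E_7$, or $A\in\Sa$ with $A\subset A\otimes A$ and rung $A$. Let $h_Z$ be the eigenvalue of $H$ on $Z$. We claim that all $h_Z$ agree.

If $\1$ occurs, $h_\1$ is given by a theta graph. The sum
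$$\Tr(H\sigma^n)=\sum_Zd_Zh_Z\varepsilon_Z^n$$
is zero for $n=0$, and is a twisted theta graph for $n=\pm1$. The $\varepsilon_Z$ with $Z\neq\1$ are distinct, since the corresponding $C_Z$ differ by less than $2\ell$. This proves the claim if there are at most three such $Z$.

Otherwise $A\otimes A=\1+A+Z_1+Z_2+Z_3$. The braid group $B_3$ acts on $\End(A\otimes A)\cong\Hom(A,A^{\otimes3})$, with $\sigma_1$ acting as multiplication by $\sigma$. The identity is an eigenvector of $\sigma_2$ with eigenvalue $\varepsilon_\1$, and the functional $\Tr(H\,\cdot\,)$ is an eigenvector with eigenvalue $\varepsilon_A$. The full twist $(\sigma_2\sigma_1^2)^2$ acts by $\theta_A^{-2}$. This gives a fourth equation
$$\Tr(H\sigma^2)=\eta\Tr(H\sigma^{-2}),\qquad \eta=\theta_A^{-2}\varepsilon_\1^{-1}\varepsilon_A^{-1},\qquad \eta^2=\varepsilon_A^2.$$
If the four equations did not determine the four unknowns, then $\varepsilon_A,\varepsilon_{Z_1},\varepsilon_{Z_2},\varepsilon_{Z_3}$ would be the roots of a monic quartic with constant term $-\eta$. Then $\prod_i\varepsilon_{Z_i}^2=1$. But $\sum_i(C_{Z_i}-2C_A)$ equals $-4$, $-8$, $-12$, $-20$ in the four types, which is not a multiple of $2\ell$. The claim follows.

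In particular, the tetrahedron with all labels equal to $A$ agrees. This finishes the proof for $F_4$ and $E_8$. In any other tetrahedron with labels in $\Sa$, the edges labeled $L$ form a single edge ($E_6$ only), two opposite edges, or a star of three edges.

The first case is given by $h_{X^*}$, and the second by $h_L$ for $E_7$. For $E_6$, expand $H$ in the basis consisting of $1$, $\sigma$ and the projection onto $X^*$. Pair this with the tree labeled $L$ in the channel in which $\sigma$ is the tree labeled $\1$. This expresses the second case by a theta graph and the first case.

Finally, $\Tr(H^3)$ for $A=X$ is a prism. It equals the square of the star tetrahedron, up to a nonzero factor which agrees. So the star agrees up to sign. We correct the sign by changing the sign of the vertex $(L,L,L)$ in $\Ca$, which affects none of the other values.
\end{proof}

For adjoint objects, relations of the following kind are the Jacobi and crossing relations of \cite{MST}.

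\begin{lemma}\label{four}
Consider a block with all four legs in $\Sa$.

(a) It is spanned by the trees with labels in $\Sa_0$ in any two channels of a triple, together with the tree labeled $\1$ in the third channel, if it exists.

(b) A crossed tree with label in $\Sa_0$, or a double crossing $\sigma^{\pm2}$, is a linear combination of planar trees with labels in $\Sa_0$ and single crossings. The coefficients can be chosen to agree.
\end{lemma}

\begin{proof}
We first work in $\Da$. Suppose all legs equal $A$, with $A\subset A\otimes A$. Then $C_A=12,24,36,60$ in the four types. The least Casimir value of a summand of $A\otimes A$ outside $\Sa_0$ is $\tau=18,36,56,96$. As $2\tau+C_A\geq4C_A$, Theorem \ref{span} applies with $s=t=\tau$ and $u=C_A$.

Any other nonzero block is of type $E_6$ or $E_7$ and has at most two legs $L$. The least Casimir value outside $\Sa_0$ is $\tau=100/3$ or $105/2$. We have $2\tau+C_X>2C_X+2C_L$, so Theorem \ref{span} applies again.

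By Lemma \ref{tetra} and the transfer principle, we obtain (a) in $\Ca$, and (b) for crossed trees. For $\sigma^{\pm2}$, use the spanning set (a) with the crossed channel of the same sign, and with the identity as the tree labeled $\1$. The pairings of $\sigma^{\pm2}$ with it are twisted theta graphs, unknots and a Hopf link, all of which agree.
\end{proof}

\section{Uniqueness of the path representation}

As in \cite{We} and \cite{MW}, we describe morphisms by their matrices in path bases, and we separate paths by the twist, which plays the role of a Jucys--Murphy element. Following Ocneanu, we call the local matrix entries cells.

\subsection{Cells}\label{cells}
For $A\in\Sa$ let $E(\la,A,\mu)=\Hom(\mu,\la\otimes A)$. We call its elements \emph{edges}, and we call $\la$ and $\mu$ \emph{$A$-neighbors} if it is nonzero.

A \emph{wheel} is a closed diagram made of a web in a disc and the boundary circle of the disc. The legs of the web divide the circle into \emph{arcs}, which are labeled by simple objects. The points where the legs meet the circle are labeled by edges. Up to dimension factors, wheels are the matrix entries of webs in path bases. A \emph{cell} is a wheel whose web is one strand, one vertex or one crossing. We call it a \emph{bigon}, a \emph{triangle} or a \emph{square}. Bigons give the duality between $E(\la,A,\mu)$ and $E(\mu,A^*,\la)$.

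Suppose that a web is drawn without closed faces. Cutting it along its inner strands and inserting dual bases of edges writes the wheel as a sum of products of cells. The arcs of each cell are distinct arcs of the wheel. The same is then true for the webs in Lemma \ref{four}(b). We say that such wheels \emph{split into cells}.

\begin{definition}
A \emph{matching} on $I\subset P_k$ is a family of linear isomorphisms between the spaces $E(\la,A,\mu)$ of $\Ca$ and of $\Da$, for $\la,\mu\in I$ and $A\in\Sa$, under which all cells with arcs in $I$ agree.
\end{definition}

By Lemma \ref{tetra} there is a matching on $\Sa_0$. The aim of this section is the following result.

\begin{proposition}\label{matching}
This matching extends to a matching on $P_k$.
\end{proposition}

For $A,B\in\Sa$ we use three kinds of \emph{elementary vectors} in $\Hom(\mu,\la\otimes A\otimes B)$.
\begin{itemize}
\item An \emph{$s$-vector} with label $\ka$ is a path in $E(\la,A,\ka)\otimes E(\ka,B,\mu)$.
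\item A \emph{$u$-vector} with label $\ka$ is a path in $E(\la,B,\ka)\otimes E(\ka,A,\mu)$, followed by a crossing of either sign.
\item A \emph{$t$-vector} is an element of $\Hom(\mu,\la\otimes Z)$ with $Z\in\Sa_0$, followed by the vertex $Z\to A\otimes B$.
\end{itemize}
Elementary covectors are defined in the same way. The pairing of an elementary vector with an elementary covector splits into cells, whose arcs are among $\la$, $\mu$ and the two labels.

Let $m(A,B)=C_A+C_B-\tau$, where $\tau$ is the least Casimir value of a summand of $A\otimes B$ outside $\Sa_0$. Theorem \ref{span} says the following. In $\Da$, the block is spanned by the $t$-vectors, the $s$-vectors with $C_\ka<s$ and the $u$-vectors of one chosen sign with $C_\ka<u$, provided that
\begin{equation}\label{ineq}
s+u>C_\la+C_\mu+m(A,B).
\end{equation}
Equality is allowed if $A=B$ and $s\neq u$. The same holds for covectors.

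\subsection{Ordering the weights}\label{order}
For $\nu\in P_k\setminus\Sa_0$, take the first entry $\pi$ in the table below for which $\nu-\pi$ is dominant. With the corresponding $\pi'$ and $Y$, put
$$\nu_0=\nu-\pi+\pi',\qquad \delta=C_\nu-C_{\nu_0},\qquad m_A=m(A,Y),\qquad m=\max_{A\in\Sa}m_A.$$
$$
\begin{array}{c|l|l|c|l|c}
 &\pi&\pi'&Y&\delta&m\\ \hline
F_4&[4],[3],[2]&0,[4],[3]&X&\geq12&6\\
 &[1]\quad(*)&[4]&X&=2j+4&6\\ \hline
E_6&[6],[5]&0,[6]&X&\geq16&8\\
 &[1],[3]&0,[1]&X^*&\geq16&8\\
 &[2],[4]&0,[2]&L&\geq24&12\\ \hline
E_7&[7],[6],[5],[4]&0,[7],[6],[5]&X&\geq51/2&12\\
 &[1],[3]&0,[1]&L&\geq36&16\\
 &[2]\quad(*)&[7]&L&=4j+20&16\\ \hline
E_8&[8],[7],[6],[5],[4],[23]&0,[8],[7],[6],[5],[4]&X&\geq60&24\\
 &[2]\quad(*)&[1]&X&\geq48&24\\
 &[3]\quad(*)&[2]&X&\geq52&24\\
 &[1]\quad(*)&[8]&X&=4j+32&24
\end{array}
$$
In the three rows which contain $j$, necessarily $\nu=j\pi$. The values of $\delta$ follow from $\delta=C_\pi-C_{\pi'}+2(\nu-\pi,\pi-\pi')$, since $\pi-\pi'$ is a nonnegative combination of simple roots. For $E_6$ and $E_7$ the maximum $m$ is attained only at $A=L$, and $m(X,L)$ is $8$ and $12$ respectively.

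We order $P_k$ totally by the Casimir value. Among weights with equal value, those from earlier rows come first. The set $\Sa_0$ is an initial segment. We now fix $\nu\notin\Sa_0$, and let $I$ be the set of earlier weights.

\begin{lemma}\label{table}
(a) The object $\nu$ occurs once in $\nu_0\otimes Y$, and no later summand has the same twist.

(b) In $\Da$, the space $\End(\nu_0\otimes Y)=\Hom(\nu_0,\nu_0\otimes Y\otimes Y^*)$ is spanned by the identity and the $s$-vectors and $u$-vectors, of one chosen sign, with labels in $I$.

(c) If $\g=F_4$ and $\nu=j\om_1$, then $\nu_0$ is the only neighbor of $\nu$ in $I\cup\{\nu\}$. In all other cases $\delta>m$.
\end{lemma}

\begin{proof}
(a) The difference $\alpha=\pi-\pi'$ is an extremal weight of $Y$, so $\nu$ occurs once. Let $\nu'=\nu_0+\alpha'$ be a later summand. Then $C_{\nu'}-C_\nu=2(\nu_0+\rho,\alpha'-\alpha)$.

In the rows without $(*)$, every other weight of $Y$ is either below $\alpha$ in the dominance order or exceeds $\alpha$ by a positive root. So $\alpha'-\alpha$ is a positive root, and $0<C_{\nu'}-C_\nu<2\ell$.

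In the rows with $(*)$, both $\alpha$ and $\alpha'$ are positive roots, so $0\leq C_{\nu'}-C_\nu<2\ell$. If $C_{\nu'}=C_\nu$, then $\nu'$ belongs to the same row as $\nu$ or to a later one. This is clearly impossible in the rows which contain $j$. In the other two rows, $\alpha'$ lies in the span of $\om_1,\om_2,\om_3$. So it is one of
$$\om_2-\om_1,\qquad \om_3-\om_2,\qquad \om_1+\om_2-\om_3,\qquad 2\om_1-\om_3.$$
If $\pi=[3]$, then $\nu'$ does not involve $\om_2$, which forces $\alpha'=\alpha$. If $\pi=[2]$, the only possibility is $\nu=i\om_1+2\om_2$ and $\nu'=(i+1)\om_1+\om_3$. But then $C_{\nu'}-C_\nu=2i+2$.

(b) Let $\tau$ be the least nonzero Casimir value in $Y\otimes Y^*$. By Theorem \ref{span} it suffices that $2\delta>2C_Y-\tau$. The right side is at most $12$, $24$, $36$, $60$ in the four types. So the inequality holds except for $\g=F_4$ and $\nu=[1]$. There $\nu_0=X$, and the claim is Lemma \ref{four}(a).

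(c) This is read off from the fusion rules and the table.
\end{proof}

\subsection{The new edges}\label{newedges}
Assume that we have a matching on $I$.

\begin{lemma}\label{edges}
Let $\mu\in I\cup\{\nu\}$ be an $A$-neighbor of $\nu$, and let $\mathcal H=\Hom(\mu,\nu_0\otimes Y\otimes A)$. If $\mu=\nu$, assume that the edges between $I$ and $\nu$ have been identified so that all cells with one arc $\nu$ agree.

Then there is an isomorphism between the spaces $\mathcal H$ of $\Ca$ and $\Da$ which preserves all elementary vectors and covectors with labels in $I$. It intertwines the projections $p_\nu$ onto the paths through $\nu$.
\end{lemma}

\begin{proof}
By Lemma \ref{table}(c) and the table, \eqref{ineq} holds with $s=u=C_\nu$. The transfer principle gives the isomorphism.

Let $T$ be the twist of $\nu_0\otimes Y$. It acts on paths through $\ka$ by $\theta_\ka$. By the lantern relation, it carries the $u$-vectors of one of the two signs to the corresponding $u$-vectors of the other sign, multiplied by a product of twists. The same is true for covectors. We use the spanning sets with these signs. Then the pairing $\langle w,Tv\rangle$ of elementary $w$ and $v$ agrees, except possibly if both are of type $t$.

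For that case, expand $T\in\End(\nu_0\otimes Y)$ in the spanning set of Lemma \ref{table}(b). The pairings of $T$ with the $s$-covectors and $u$-covectors agree by what we have just said. Its pairing with the identity is $\Tr T$, which agrees. So the coefficients of the expansion can be chosen to agree. Now insert the terms of the expansion between $w$ and $v$. The identity gives $\langle w,v\rangle$, an $s$-vector gives a product of two triangles, and a $u$-vector gives a wheel whose web is a crossed tree. (If $v$ or $w$ has $Z=\1$, these diagrams only simplify.) All of them split into cells which agree.

So the isomorphism intertwines $T$. It also intertwines the projections $p_\ka$ for $\ka\in I$, since these are built from $s$-vectors and $s$-covectors. By Lemma \ref{table}(a), $p_\nu$ is $1-\sum_{\ka\in I}p_\ka$ times a polynomial in $T$, with the same polynomial in both categories.
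\end{proof}

In each category choose a nonzero $\iota\in E(\nu_0,Y,\nu)$, with dual edge $\iota^*$. Since $p_\nu\mathcal H=\iota\otimes E(\nu,A,\mu)$, the lemma identifies the spaces $E(\nu,A,\mu)$ of the two categories. By duality it identifies the spaces $E(\mu,A^*,\nu)$. For $\mu\in I$ we adopt these identifications. Then the bigons with one arc $\nu$ agree. The two choices of $\iota$ correspond to each other, because $\iota\otimes\iota^*$ is the image under $p_\nu$ of a $t$-vector.

For $\mu=\nu$ the object $A$ is self-dual, and we get two identifications of $E(\nu,A,\nu)$. Let $\Phi$ be the one obtained from $\mathcal H$, and $\Phi'$ the one obtained from its dual. We will see that $\Phi=\Phi'$.

\begin{corollary}\label{side}
Let $\g$ be $F_4$ or $E_8$. Then every cell with arcs in $I\cup\{\nu\}$ in which an arc $\nu_0$ is adjacent to an arc $\nu$ agrees. For cells with two adjacent arcs $\nu$, we assume here that $\Phi$ and $\Phi'$ are defined and equal.
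\end{corollary}

\begin{proof}
Here $A=Y=X$. The isomorphism of Lemma \ref{edges} intertwines $\sigma$, since $\sigma$ maps a spanning set of elementary vectors to multiples of elementary vectors. The squares in question are matrix entries of $\sigma^{\pm1}$ on $\mathcal H$, and the triangles are coordinates of $t$-vectors.
\end{proof}

\subsection{Removing an arc}
From now on all arcs lie in $I\cup\{\nu\}$. In this subsection we exclude the case $\g=F_4$, $\nu=j\om_1$, so that $\delta>m$.

Consider a square with strands $A$ and $B$. Suppose it has an arc $\nu$, and let $\la$ be the opposite arc. For a real number $r$ consider the condition
\begin{equation}\label{good}
\delta+r-C_\la>m_A+m_B,\qquad\text{with equality allowed if } A=B=Y=Y^*.
\end{equation}
We call the arc $\nu$ \emph{good} if \eqref{good} holds for $r=C_\nu$.

\begin{lemma}\label{reduce}
Consider a triangle with a chosen arc $\nu$, or a square with a chosen good arc $\nu$. Assume that all cells with fewer arcs $\nu$ agree. Then the given cell agrees. Here an edge in $E(\nu,A,\nu)$ which follows or precedes the chosen arc is identified by $\Phi$ or $\Phi'$ respectively.
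\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be the arcs adjacent to the chosen one. Insert $\iota^*\iota$ into the chosen arc. This creates an arc $\nu_0$, bridged by a strand $Y$. On one side we now have a vector in the space $\mathcal H$ for $\mu$, and on the other side a covector for $\mu'$. By Lemma \ref{edges} both are combinations of elementary ones, with coefficients which agree. We may prescribe the two crossing signs. By \eqref{ineq}, we may assume that the $s$-labels lie in $I$ and that the $u$-labels $x$ satisfy
\begin{equation}\label{xbound}
C_x\leq C_\nu-\delta+m<C_\nu.
\end{equation}
In each term the chosen arc has disappeared. So a term agrees if it splits into cells. Terms which contain an $s$-vector or an $s$-covector do split.

\emph{Triangles.} Choose the signs so that $Y$ passes over both legs. A term of type $(t,t)$ has a web with at most three legs, which is a multiple of a vertex or a strand. The factor agrees by Lemma \ref{tetra}. A term of type $(t,u)$ has a crossed tree as its web. In a term of type $(u,u)$ we slide $Y$ across the vertex, which leaves a web without closed faces. So all terms split.

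\emph{Squares.} Let $A$ be the strand which starts between $\nu$ and $\mu$, and $B$ the other one. Choose the signs so that the height of $Y$ lies between the heights of $A$ and $B$. A term of type $(t,t)$ has a crossed tree as its web. In a term of type $(t,u)$, the strand which does not meet the vertex passes over both legs it crosses, or under both. We slide it across the vertex, and the wheel splits.

A term of type $(u,u)$ is a wheel with three pairwise crossing strands. Its arcs and legs are, in cyclic order,
$$\nu_0\ \ A\ \ x\ \ Y\ \ y\ \ B\ \ \la\ \ A\ \ \mu'\ \ Y\ \ x'\ \ B,$$
with $y=\mu$. We show that all such wheels agree, for arbitrary edges, where $x$ and $x'$ satisfy \eqref{xbound}, and $y=\mu$ or $C_y<C_\mu$. We use induction on $C_x+C_y$ and the following two moves.

\emph{First move.} The two edges next to $x$, together with the crossing of $A$ and $Y$, form a $u$-vector with label $x$ in the block from $\nu_0$ to $y$. Suppose that
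\begin{equation}\label{move1}
C_\nu+C_x>C_{\nu_0}+C_y+m_A,
\end{equation}
or that equality holds and $A=Y$. By \eqref{ineq}, this vector is a combination of $t$-vectors, $s$-vectors with labels $\ka\in I$, and $u$-vectors of the same sign with Casimir value less than $C_x$. The pairings needed for the transfer principle have fewer arcs $\nu$ than the given square. So the coefficients agree.

An $s$-vector gives a wheel which splits into squares with arcs $(\ka,y,\la,\mu')$ and $(\nu_0,\ka,\mu',x')$. A $t$-vector gives a term of type $(t,u)$. A $u$-vector gives a wheel covered by the induction hypothesis.

\emph{Second move.} By the third Reidemeister move, slide $Y$ across the crossing of $A$ and $B$. Now the two edges next to $y$, together with the crossing of $Y$ and $B$, form a $u$-vector with label $y$ in the block from $x$ to $\la$. Suppose that
\begin{equation}\label{move2}
r+C_y>C_x+C_\la+m_B,
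\end{equation}
where $r=C_\nu$. We expand this vector as before, with $s$-labels $\ka$ satisfying $C_\ka<r$. An $s$-vector gives squares with arcs $(\nu_0,x,\ka,x')$ and $(\ka,\la,\mu',x')$. For a $t$-vector we slide $A$ across the vertex, and the wheel splits. A $u$-vector lowers $C_y$.

One of the two moves always applies. Indeed, if \eqref{move1} and \eqref{move2} both fail, adding the opposite inequalities gives
$$\delta+r-C_\la\leq m_A+m_B.$$
If $A=Y$ and the first move does not apply, this inequality is strict. This contradicts \eqref{good}.
\end{proof}

\subsection{The remaining squares}

\begin{lemma}\label{bad}
Exclude the case $\g=F_4$, $\nu=j\om_1$. Consider a square with $n\geq1$ arcs $\nu$, none of them good. Assume that the cells with fewer than $n$ arcs $\nu$ agree, and that $\Phi=\Phi'$ if $n\geq2$. Then the square agrees.
\end{lemma}

\begin{proof}
Choose an arc $\nu$, with opposite arc $\la$. By the table in Section \ref{order}, we are in one of these cases.
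\begin{itemize}
\item[(i)] $\g=E_6$, $\nu\in\{[3],[5]\}$ and $\la=\nu$.
\item[(ii)] $\g=E_7$, $\nu\in\{[2],[22]\}$ and $\la=\nu$.
\item[(iii)] $\g=E_8$ and $\nu=j\om_1$ with $j\leq3$.
\end{itemize}
Indeed, for $E_6$ we must have $\delta=16$, $A=B=L$ and $C_\la=C_\nu$. The first equation forces $\nu\in\{[3],[5]\}$, and the others force $\la=\nu$. For $E_7$ and $\nu=[2]$, all earlier weights have $C_\la\leq C_\nu-33/2$. For $\nu=[22]$ we have $C_\nu=112$ and $\delta=28$. The earlier weights in $R$ have $C_\la\leq108$. If $\la\notin R$, then $C_\la<112$ and $m_A+m_B=28$.

Let $r$ be the least Casimir value of a neighbor of $\la$ along $Y$ or $Y^*$ which is later than $\nu$, or a large number if there is none. We check \eqref{good} for this $r$, counting only neighbors which can occur as $s$-labels in the second move. Note that distinct $L$-neighbors in type $E$ have Casimir values differing by at least $4$.

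In case (ii), $r-C_\la\geq14$ for $\nu=[2]$, and $r-C_\la\geq4$ for $\nu=[22]$. In case (iii), $r-C_\la$ is at least $24$, $10$, $4$ for $j=1,2,3$. For $j=1,2$ this holds because the Casimir values of $E_8$ which follow $96$ and $200$ are $120$ and $210$. So \eqref{good} holds in these two cases.

Case (i) needs no change of $r$. There $\delta=m_A+m_B=16$, so with $r=C_\nu$ both moves can fail only if $C_y-C_x=8$. But the Casimir values in $I\cup\{\nu\}$ are $0$, $52/3$, $24$ and $100/3$, and no two of them differ by $8$. So the proof of Lemma \ref{reduce} applies as it stands.

In cases (ii) and (iii) we repeat that proof with the new $r$. The only difference is that the $s$-label $\ka=\nu$ may occur in the second move. It occurs in squares with arcs
$$(\nu_0,x,\nu,x'),\qquad (\nu,\la,\mu',x'),\qquad (x,y',\la,\nu),$$
where $y'=y$ or $C_{y'}<C_y$, and in triangles and bigons on some of these arcs. The last square arises in the transfer principle. We must show that these cells agree.

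In case (ii) we have $\la=\nu$. The cells in question have at most $n$ arcs $\nu$. Each of the squares has an arc $\nu$ opposite to one of $\nu_0$, $x'$, $x$, and this arc is good by the list above. So Lemma \ref{reduce} applies to them.

In case (iii), the only neighbors of $\nu$ in $I$ are $\nu_0$ and, for $j\geq2$, the weight $\nu-\alpha_1$. The Casimir value of the latter is $C_\nu-2j$, which violates \eqref{xbound}. So $x=\nu_0$ whenever $x$ is adjacent to $\nu$, and likewise for $x'$. Hence the cells agree by Corollary \ref{side}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{matching}]
We extend a matching from $I$ to $I\cup\{\nu\}$. Identify the edges between $I$ and $\nu$ as in Section \ref{newedges}. If $\g=F_4$ and $\nu=j\om_1$, we are done by Lemma \ref{table}(c) and Corollary \ref{side}. Otherwise, Lemmas \ref{reduce} and \ref{bad} show that all cells with one arc $\nu$ agree. So Lemma \ref{edges} applies to $\mu=\nu$, and $\Phi$ and $\Phi'$ are defined.

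To prove $\Phi=\Phi'$, we show that $\Phi$ preserves the bigon pairing of two edges $f,f'\in E(\nu,A,\nu)$. By linearity we may assume $\iota\otimes f'=p_\nu v$, where $v$ is a $t$-vector or a $u$-vector with label $x\in I$. The bigon is then the pairing of $v$ with the covector formed by $f$ and $\iota^*$. This is a triangle with arcs $(\nu_0,\nu,\nu)$ or a square with arcs $(\nu_0,x,\nu,\nu)$, in which $f$ follows the first arc $\nu$. In the square this arc is opposite to $\nu_0$, so it is good because $2\delta>2m$. Lemma \ref{reduce} shows that the cell agrees when $f$ is identified by $\Phi$. Hence $\Phi=\Phi'$, and the bigons with two arcs $\nu$ agree.

Lemmas \ref{reduce} and \ref{bad} now treat the cells with two, three and four arcs $\nu$, in this order.
\end{proof}

\section{Classification of tensor categories of exceptional type}

\subsection{The equivalence}
A \emph{word} is a tensor product of objects in $\Sa$.

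\begin{theorem}\label{rigidity}
Let $k\geq3$, and $k\geq4$ for $E_8$. Let $\Ca$ be a ribbon category of type $\g_k$ with the same twists and dimensions as $\Da$. Then $\Ca$ is ribbon equivalent to $\Da$. Every morphism between words is a linear combination of webs.
\end{theorem}

\begin{proof}
For a word $w$, the space $\Hom(\la,w)$ is a direct sum, over the paths from $\1$ to $\la$, of tensor products of edge spaces. So the matching of Proposition \ref{matching} identifies these spaces in $\Ca$ and $\Da$. This gives linear isomorphisms
$$\Psi:\Hom_\Ca(w,w')\to\Hom_\Da(w,w')$$
which are compatible with composition. The matrix entries of a single cup, cap, vertex or crossing, placed anywhere in a word, are given by cells. Hence $\Psi$ takes each web of $\Ca$ to the same web of $\Da$.

We claim that in either category each $\la$ can be realized as a summand of a word $w_\la$, so that its idempotent and all edges are linear combinations of webs. This is clear on $\Sa_0$. In the step from $I$ to $I\cup\{\nu\}$ take $w_\nu=w_{\nu_0}\otimes Y$. The idempotent $\iota\iota^*$ is a combination of elementary vectors. So are the vectors $\iota\otimes f$ for the new edges $f$, first those joining $\nu$ to $I$ and then those joining $\nu$ to itself. The same holds for covectors. Elementary vectors are composed of webs and edges already treated, so the claim follows.

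The matrix units of the path bases are composed of edges. Hence webs span $\Hom(w,w')$. As $\Psi$ preserves webs, it also preserves tensor products, braidings and twists. Both categories are the additive and idempotent completions of their subcategories of words, so $\Psi$ extends to a ribbon equivalence.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{classification}
Let $\g$ be of type $F_4$, $E_6$, $E_7$ or $E_8$, and let $k\geq1$. Every modular category of type $\g_k$ is braided equivalent to a Galois conjugate of $\Ca(\g,k)$. A ribbon category of type $\g_k$ which is not modular is a twist of such a conjugate, and can exist only for $E_6$ with $3\nmid k$ and for $E_7$ with $k$ odd.

For $k\geq3$, and $k\geq4$ for $E_8$, two modular categories of type $\g_k$ are ribbon equivalent if and only if their modular data agree up to relabeling.
\end{theorem}

\begin{proof}
The lowest levels are covered by Lemma \ref{low}. For the others, Lemma \ref{modular} reduces us to the modular case. By Proposition \ref{data}, a Galois conjugate of $\Ca$, with a suitable ribbon structure, has the twists and dimensions of $\Da$. It is equivalent to $\Da$ by Theorem \ref{rigidity}.

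If two modular categories have the same modular data, the same conjugation and the same change of ribbon structure take both to categories equivalent to $\Da$. So they are equivalent. The converse is clear.
\end{proof}

\subsection{Discussion of results and future directions}
1. Together with \cite{MW}, Theorem \ref{classification} classifies the ribbon categories with the fusion rules of any exceptional Lie algebra at any positive integer level. The generation statement in Theorem \ref{rigidity} takes the place of the surjectivity of the braid representations proved in \cite{MW} for $G_2$.

2. The results of \cite{MW} also cover generic $q$, and roots of unity which do not correspond to an integer level. We have not treated the analogous cases here. Among our four types, additional fusion rings of the second kind occur only for $F_4$, when $q^2$ has odd order. To reach them by our method one would need Theorem \ref{span} for the corresponding quotients of tilting categories. We have also assumed a ribbon structure throughout.

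3. Theorem \ref{span}(a) and its proof hold for every simple Lie algebra. Section 4 needs a set $\Sa$ for which each weight admits a step down with $\delta$ about twice as large as $m$, or larger. It would be interesting to find a version of the induction which needs no table and includes the spinor representations in types $B$ and $D$.

\begin{thebibliography}{DGNO}
\bibitem[AM]{AM} G. Anderson and G. Moore, Rationality in conformal field theory, Comm. Math. Phys. 117 (1988).
\bibitem[BK]{BK} B. Bakalov and A. Kirillov, \emph{Lectures on tensor categories and modular functors}, AMS, 2001.
\bibitem[BD+]{BDG} P. Bonderson, C. Delaney, C. Galindo, E. Rowell, A. Tran and Z. Wang, On invariants of modular categories beyond modular data, arXiv:1805.05736.
\bibitem[Co]{Co} D. Copeland, Classification of ribbon categories with the fusion rules of $SO(N)$, thesis, UC San Diego, 2020.
\bibitem[CGY]{CGY} T. Creutzig, T. Gannon and J. Yang, Classification and VOA reconstruction of braided fusion categories of type $\mathfrak{sl}_N$, arXiv:2611.41450.
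\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, On braided fusion categories I, Selecta Math. 16 (2010).
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, AMS, 2015.
\bibitem[FK]{FK} J. Fr\"ohlich and T. Kerler, \emph{Quantum groups, quantum categories and quantum field theory}, Lecture Notes in Math. 1542, Springer, 1993.
\bibitem[GS]{GS} T. Gannon and A. Schopieray, Algebraic number fields generated by Frobenius--Perron dimensions in fusion rings, arXiv:1912.12260.
\bibitem[HL]{HL} Y.-Z. Huang and J. Lepowsky, Intertwining operator algebras and vertex tensor categories for affine Lie algebras, Duke Math. J. 99 (1999).
\bibitem[KW]{KW} D. Kazhdan and H. Wenzl, Reconstructing monoidal categories, Adv. Soviet Math. 16 (1993).
\bibitem[LW]{LW} J. Liu and X. Wang, A Kazhdan--Lusztig correspondence at admissible levels in type $A$, arXiv:2611.39815.
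\bibitem[MW]{MW} L. Martirosyan and H. Wenzl, Reconstruction of tensor categories of type $G_2$, arXiv preprint, October 2025.
\bibitem[MPS]{MPS} S. Morrison, E. Peters and N. Snyder, Categories generated by a trivalent vertex, Selecta Math. 23 (2017).
\bibitem[MST]{MST} K. Morrison, N. Snyder and D. Thurston, Towards the quantum exceptional series, arXiv:2402.03637.
\bibitem[Mu]{Mu} M. M\"uger, On the structure of modular categories, Proc. London Math. Soc. 87 (2003).
\bibitem[Ro]{Ro} E. Rowell, Braid representations from quantum groups of exceptional Lie type, arXiv:1004.4133.
\bibitem[SW]{SW} A. Savage and B. Westbury, Quantum diagrammatics for $F_4$, arXiv:2204.11976.
\bibitem[Sa]{Sa} S. Sawin, Closed subsets of the Weyl alcove and TQFTs, Pacific J. Math. 228 (2006).
\bibitem[TK]{TK} A. Tsuchiya and Y. Kanie, Vertex operators in conformal field theory on $\mathbb P^1$ and monodromy representations of braid group, Adv. Stud. Pure Math. 16 (1988).
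\bibitem[TW]{TW} I. Tuba and H. Wenzl, On braided tensor categories of type $BCD$, J. Reine Angew. Math. 581 (2005).
\bibitem[Va]{Va} C. Vafa, Toward classification of conformal theories, Phys. Lett. B 206 (1988).
\bibitem[We]{We} H. Wenzl, On tensor categories of Lie type $E_N$, $N\neq9$, Adv. Math. 177 (2003).
\end{thebibliography}

\end{document}
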